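\documentclass[prd,aps,nofootinbib]{revtex4}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\proof}{\noindent {\bf Proof. }}
\newcommand{\qed}{\hfill $\Box$ \vspace{.3cm}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cR}{{\cal R}}

\begin{document}

\title{Strongly well posed boundary conditions for coupled wave equations
with application to geometric boundary data for Einstein's equations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Kreiss, Reula, Sarbach and Winicour proved well posedness for quasilinear
wave systems whose boundary conditions are of Sommerfeld type up to a
nilpotent coupling. We extend their theorem, by energy estimates, to all
first order boundary conditions whose determinant has no zero on a certain
family of complex discs. This requirement is necessary for the estimates
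to hold. We then show that the larger class contains geometric boundary
conditions for the vacuum Einstein equations in every spacetime dimension
greater than three. They prescribe the extrinsic curvature of the boundary
plus an explicit expression in the first derivatives of its intrinsic
metric. The resulting problem is strongly well posed, locally in time, and
its data determine the spacetime up to a diffeomorphism fixing the initial
surface and the boundary. No derivatives are lost, and no convexity,
umbilicity or smallness is assumed. In four dimensions, a plane boundary
reflects gravitational waves incident at an angle $\vartheta$ with
relative amplitude at most $\tan^6(\vartheta/2)$.
\end{abstract}

\maketitle

\section{Introduction and main results}

Well posed formulations of the initial-boundary value problem (IBVP) for
Einstein's vacuum equations were found by Friedrich and Nagy \cite{FN} in
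tetrad variables and by Kreiss and Winicour \cite{KW06} in the harmonic
gauge (see \cite{ST} for a review). Kreiss, Reula, Sarbach and Winicour
\cite{KRSW07,KRSW} derived the harmonic result from a general theorem on
quasilinear wave systems with triangularly coupled Sommerfeld conditions.
In these formulations the boundary data depend on the gauge. The question
whether they can be replaced by data built from the intrinsic metric and
the extrinsic curvature of the boundary was left open in \cite{KRSW}. It
is closely tied to Friedrich's problem of geometric uniqueness
\cite{F09}.

There are several partial answers. Winicour \cite{W09} gave the Sommerfeld
data a geometric meaning relative to a background metric. Kreiss and
Winicour \cite{KW13} combined three geometric data with three boundary
conditions on the harmonic coordinates. Fournodavlos and Smulevici
\cite{FS} proved existence and geometric uniqueness for totally geodesic
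and umbilic boundaries, where there are no free functions to prescribe. An
and Anderson require the data to be invariant under the diffeomorphisms
that fix the initial surface and the boundary pointwise, and we adopt this
meaning of ``geometric''. They proved well posedness for Dirichlet data,
with loss of derivatives, under a convexity assumption on the Brown--York
tensor which cannot be dropped \cite{AA1}. Their twisted Dirichlet data
\cite{AA2} need no such assumption but are not fully geometric. The
geometric data consisting of the conformal class and the mean curvature
give an ill posed linearized problem in a spherical cavity \cite{LRSW}.
Most recently, Seifert, Abalos and Lehner \cite{SAL} showed for
perturbations of flat space that no data containing the conformal class
are strongly well posed.

To our knowledge, no freely specifiable geometric boundary data have been
shown to be well posed for arbitrary time-like boundaries, or to be
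strongly well posed. In this paper we construct data with both
properties. They lie outside the scope of the theorem of \cite{KRSW}, so
we first extend that theorem as far as its estimates allow.

\subsection{Main theorem}

Let $\Sigma$ be a compact manifold of dimension $d\geq 2$ with smooth
boundary. Put $M=[0,t_1]\times\Sigma$, $\Sigma_t=\{t\}\times\Sigma$,
$\cT_t=[0,t]\times\partial\Sigma$ and $\cT=\cT_{t_1}$. Let $E\to M$ and
$E'\to\cT$ be real vector bundles of rank $\ell$, and let $\nabla$ denote
fixed connections on $E$ and $TM$. We study the problem
\begin{eqnarray}
g^{ab}(\Phi)\nabla_a\nabla_b\Phi &=& S(\Phi,\nabla\Phi)
   \qquad\mbox{on } M, \label{eq:wave}\\
B^a(\Phi)\nabla_a\Phi &=& b(\Phi)+G \qquad\mbox{on } \cT, \label{eq:bc}
\end{eqnarray}
with $\Phi$ and $\nabla_t\Phi$ given on $\Sigma_0$. The section $\Phi$
takes values in an open set ${\cal O}\subset E$, the coefficients $B^a$
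map $E$ to $E'$, and $G$ is the boundary datum. All coefficients are
smooth functions of their arguments and of the base point. The metric
$g_{ab}(\Phi)$ is Lorentzian, with each $\Sigma_t$ space-like and $\cT$
time-like.

We write $O(t^\infty)$ for a smooth quantity that vanishes to infinite
order at $t=0$. The data are {\em compatible} if some smooth $\bar\Phi$
with the given initial values satisfies (\ref{eq:wave},\ref{eq:bc}) up to
errors $O(t^\infty)$. By Borel's lemma this is equivalent to the usual
corner conditions of all orders.

On $\cT$, let $N$ be the outward unit normal. Let $T$ be the future unit
vector tangent to $\cT$ and orthogonal to $\partial\Sigma_t$, and let
$e_A$, $A=1,\dots,d-1$, be an orthonormal frame of $\partial\Sigma_t$. Set
$K=T+N$ and $L=T-N$. Denote by ${\cal D}$ the set of complex null
covectors $k$ with
\begin{equation}
k(K)=1,\qquad k(e_A)=\zeta\omega_A,\qquad k(L)=\zeta^2,
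\label{eq:disc}
\end{equation}
where $\omega$ is a real unit vector and $\zeta\in\mathbb{C}$,
$|\zeta|\leq 1$. With $B(k)=B^ak_a$, we call the boundary condition
{\em admissible} if
\begin{equation}
\det B(k)\neq 0\qquad\mbox{for all } k\in{\cal D}.
\label{eq:adm}
\end{equation}

Using fixed positive definite metrics, we define
\begin{displaymath}
\|\Phi\|_m^2(t)=\sum_{j\leq m}\int_{\Sigma_t}|\nabla^j\Phi|^2,\qquad
[\Phi]_m^2(t)=\sum_{j\leq m}\int_{\cT_t}|\nabla^j\Phi|^2,\qquad
|G|_m(t)=\|G\|_{H^m(\cT_t)} .
\end{displaymath}
The first two norms contain derivatives in all spacetime directions.

\begin{theorem}
\label{thm:main}
Assume (\ref{eq:adm}) at every point of ${\cal O}$ over $\cT$.
\begin{enumerate}
\item[(a)] Smooth compatible data determine a unique smooth solution of
(\ref{eq:wave},\ref{eq:bc}) on some interval $[0,t_*]$, $t_*>0$. If the
solution exists on all of $M$, the same is true for all compatible data
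that are sufficiently close in $C^\infty$.
\item[(b)] For each compact subset of ${\cal O}$ there is an $m_0$ such
that any two smooth solutions with values in this subset satisfy
\begin{equation}
\|\Phi-\Phi'\|_m^2(t)+[\Phi-\Phi']_m^2(t)\leq
C\left\{\|\Phi-\Phi'\|_m^2(0)+|G-G'|_{m-1}^2(t)\right\},
\qquad m\geq m_0 .
\label{eq:lip}
\end{equation}
The constant depends on the solutions only through a bound for
$\|\Phi\|_{m+1}$ and $\|\Phi'\|_{m+1}$.
\end{enumerate}
Conversely, consider constant coefficients $B^a$ on the half-space
$x\leq0$ of Minkowski spacetime. If, for some $m\geq1$,
\begin{equation}
\|\Phi\|_m^2(t)+[\Phi]_m^2(t)\leq C\left\{\|\Phi\|_m^2(0)
+|B^a\nabla_a\Phi|_{m-1}^2(t)
+\int_0^t\|g^{ab}\nabla_a\nabla_b\Phi\|_{m-1}^2\right\}
\label{eq:strong}
\end{equation}
holds on $[0,t_1]$ for all smooth $\Phi$ of compact support, then
(\ref{eq:adm}) holds.
\end{theorem}

We call a problem {\em strongly well posed} if (a) and (b) hold. The
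conditions treated in \cite{KRSW} are $B^a=(T'^a+\alpha N^a)I-c^a$. Here
$\alpha>0$, $T'$ is a future unit vector tangent to $\cT$, and $c^a$ can
be made arbitrarily small by a change of basis in the fibre.

\begin{lemma}
\label{lem:old}
For these conditions $\det B(k)=(k(T')+\alpha k(N))^\ell$, and they are
admissible.
\end{lemma}

\proof The matrix $c^ak_a$ has arbitrarily small conjugates, so it is
nilpotent. This gives the determinant. Write
$T'=\cosh\beta\,T+\sinh\beta\,e_1$. On ${\cal D}$ we have
$2(k(T')+\alpha k(N))=a_0+a_1\zeta+a_2\zeta^2$ with
$a_0=\cosh\beta+\alpha$, $a_1=2\omega_1\sinh\beta$ and
$a_2=\cosh\beta-\alpha$. Since $|a_2|<a_0$ and $|a_1|<a_0+a_2$, the
Schur--Cohn test excludes zeros with $|\zeta|\leq1$. \qed

Thus Theorem \ref{thm:main} contains the main theorem of \cite{KRSW}. To
see the gain, consider $B(k)=k(K)I-c^Ak(e_A)$. This is admissible exactly
when every $c^A\omega_A$ has spectral radius less than one, whereas the
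smallness hypothesis on $c^A$ forces the spectral radius to be zero.

Condition (\ref{eq:adm}) is the uniform Kreiss--Lopatinskii condition in a
rational parametrization (see Sect.~\ref{sec:nec}). The sufficiency of
that condition is classical in the theory of pseudodifferential
symmetrizers \cite{K70,Sak,Met,BS}, and we do not claim it as new. Energy
integrals under this condition have been studied by Gordienko \cite{Gor}
for the scalar wave equation; see also Marchuk \cite{Mar} on the vector
wave equation. What our proof adds is a direct derivation, for any number
of fields and dimensions, from the scalar energy identity and Plancherel's
theorem. The main novelty of the paper is the following application.

\subsection{Einstein's equations with geometric boundary data}

Let $d\geq3$ and $\Lambda\in\mathbb{R}$, and consider
$R_{ab}=\Lambda g_{ab}$ on $M$. Let $\gamma_{ab}$ be the metric induced on
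$\cT$, and let $\chi_{ab}$, the tangential part of
$\frac12\pounds_Ng_{ab}$, be the extrinsic curvature. Fix any connection
on $\cT$ independently of $g_{ab}$, and write $\gamma_{ab|c}$ for the
corresponding derivative of $\gamma_{ab}$. We take components in the frame
$(e_0=T,e_A)$ and sum over repeated capital indices. Put
\begin{displaymath}
\sigma=\frac{2(d-2)}{d-1},\qquad
\theta=\frac12\gamma_{AA|0}-\gamma_{0A|A},\qquad
Z=\gamma_{00|0}+2\theta-\frac74\sigma\gamma_{AA|0}.
\end{displaymath}
Note that $1\leq\sigma<2$, with $\sigma=1$ in four spacetime dimensions.
We define a symmetric tensor $\cB_{ab}$ on $\cT$ by
\begin{eqnarray}
\cB_{00}&=&\chi_{00}+\frac12\gamma_{00|0}+\frac{Z}{2}
   +\frac{\theta}{8\sigma},\label{eq:B00}\\
\cB_{0A}&=&\chi_{0A}+\gamma_{0A|0}
   +\frac{1}{4\sigma}\left(\gamma_{AB|B}-\gamma_{BB|A}\right)
   -\frac1{16}\gamma_{BB|A},\label{eq:B0A}\\
\cB_{AB}&=&\chi_{AB}+\frac12\gamma_{AB|0}+\gamma_{0(A|B)}
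   +\frac{Z}{2(d-2)}\,\delta_{AB}.\label{eq:BAB}
\end{eqnarray}
Our boundary condition is
\begin{equation}
\cB_{ab}(g)=q_{ab},
\label{eq:geo}
\end{equation}
where $q_{ab}$ is a given symmetric tensor on $\cT$.

A {\em data set} consists of the first and second fundamental forms of
$\Sigma_0$, the tensor $q_{ab}$, and the value of $g_{ab}$ at the points
of the corner $\partial\Sigma_0$. The last item amounts to the lapse and
shift at the corner, and it fixes the angle between $\Sigma_0$ and $\cT$.
All these data are invariant under diffeomorphisms that fix
$\Sigma_0\cup\cT$ pointwise.

A data set is {\em compatible} if its initial and corner parts are induced
by a smooth metric $\bar g$, with $\Sigma_0$ space-like and $\cT$
time-like, such that
\begin{equation}
R_{ab}(\bar g)-\Lambda\bar g_{ab}=O(t^\infty),\qquad
\cB_{ab}(\bar g)-q_{ab}=O(t^\infty).
\label{eq:compat}
\end{equation}
This is necessary for the existence of a smooth solution. It expresses the
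constraint equations on $\Sigma_0$ and the corner conditions. It restricts
$q_{ab}$ only through its Taylor series at $t=0$.

\begin{theorem}
\label{thm:einstein}
Let $d\geq3$.
\begin{enumerate}
\item[(a)] Every smooth compatible data set is induced by a smooth
solution of $R_{ab}=\Lambda g_{ab}$ on $[0,t_*]\times\Sigma$, for some
$t_*>0$.
\item[(b)] If two smooth solutions induce the same data, then near
$\Sigma_0$ they are related by a diffeomorphism that fixes
$\Sigma_0\cup\cT$ pointwise.
\item[(c)] In the harmonic gauge relative to any background metric, the
reduced Einstein equations are strongly well posed when (\ref{eq:geo}) and
the gauge condition are imposed on $\cT$. In particular, (\ref{eq:lip})
holds with $\Phi=g$ and $G=q$.
\item[(d)] Let $g$ be a solution on $M$ and fix $m$. Compatible data
sufficiently close in $C^\infty$ to those of $g$ are induced by a solution
on $M$ which is as close to $g$ in $\sup_t\|\cdot\|_m$ as we wish.
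\end{enumerate}
\end{theorem}

Locally in time, compatible data sets therefore parametrize {\em all}
smooth vacuum spacetimes on $M$ with time-like boundary, modulo
diffeomorphisms fixing $\Sigma_0\cup\cT$. The operator $\cB$ refers to a
foliation and a connection on $\cT$, but to no structure in the interior.
Remark \ref{rem:sharp} shows that some auxiliary structure on $\cT$ is
unavoidable for admissibility, as is the restriction $d\geq3$.

Theorem \ref{thm:main} is proved in Sects.~\ref{sec:scalar} and
\ref{sec:systems}, and Theorem \ref{thm:einstein} in
Sect.~\ref{sec:einstein}.

\section{Flux inequalities for a single wave equation}
\label{sec:scalar}

We work in a chart $(t,y^A,x)$ induced by a chart of $\Sigma$, with
$x\leq0$ and $\cT=\{x=0\}$. We take the chart so thin that the surfaces
$x={\rm const}$ are time-like. The frame $T,N,e_A$ is then defined on each
of these surfaces, and its components can be chosen as smooth functions of
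$g_{ab}$. For a smooth function $w$ with spatially compact support in the
chart, put
\begin{displaymath}
|Dw|^2=\sum_A(e_Aw)^2,\qquad
\rho(w)=\|w\|_1^2(0)+\int_0^t\left(\|w\|_1^2
+\|g^{ab}\partial_a\partial_bw\|_0^2\right).
\end{displaymath}
Here and in the proof of Lemma \ref{lem:est}, boundary integrals use the
measure induced by $g_{ab}$.

\begin{lemma}
\label{lem:flux}
With a constant depending only on $C^1$ bounds for the metric, its inverse
and the frame,
\begin{eqnarray}
\int_{\cT_t}|Dw|^2&\leq&\int_{\cT_t}(Kw)^2+C\rho(w),\label{eq:fK}\\
\int_{\cT_t}(Lw)^2&\leq&\int_{\cT_t}|Dw|^2+C\rho(w),\label{eq:fL}\\
\|w\|_1^2(t)&\leq&C\int_{\cT_t}(Kw)^2+C\rho(w).\label{eq:fT}
\end{eqnarray}
\end{lemma}

\proof Let $\Theta_{ab}=\partial_aw\,\partial_bw
-\frac12g_{ab}g^{cd}\partial_cw\,\partial_dw$, and let $n$ be the future
unit normal of $\Sigma_t$. For a future causal vector field $u$, the
divergence theorem applied to $\Theta^a{}_bu^b$ gives
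\begin{displaymath}
0\leq\int_{\Sigma_t}\Theta(u,n)\leq\int_{\cT_t}\Theta(u,N)+C\rho(w).
\end{displaymath}
Now take $u=K,L,T$ and use
\begin{displaymath}
2\Theta(K,N)=(Kw)^2-|Dw|^2,\qquad
2\Theta(L,N)=|Dw|^2-(Lw)^2,\qquad
4\Theta(T,N)=(Kw)^2-(Lw)^2 .
\end{displaymath}
For (\ref{eq:fT}), note that $\Theta(T,n)$ is positive definite in
$\partial w$ and that $\|w\|_0^2(t)\leq C\rho(w)$. \qed

The idea of tilting $u$ out of the boundary is taken from
\cite{KRSW07,KRSW}. We tilt it all the way to the light cone in order to
obtain the coefficient one in (\ref{eq:fK}). That inequality can then be
iterated any number of times.

\section{Coupled systems and proof of the main theorem}
\label{sec:systems}

In \cite{KRSW} the coupling is made small by rescaling the fields. We make
it small by differentiating the equations sufficiently often.

\subsection{An algebraic identity}

We use $\kappa=k(K)$, $\eta_A=k(e_A)$ and $\mu=k(L)$ as coordinates for
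$k$. The symbol of the wave operator is $p(k)=\eta_A\eta_A-\kappa\mu$.

\begin{lemma}
\label{lem:alg}
Let $B$ range over a compact set of admissible coefficients. For all
sufficiently large $m$ there are real homogeneous polynomials $Q$ (matrix
valued), $Q'$ and $r_j$, of degrees $m-1$, $m-2$ and $j$, such that
\begin{equation}
\kappa^mI=Q(k)B(k)+Q'(k)p(k)I+\sum_{j=0}^mr_j(\eta)\kappa^{m-j}I,
\qquad \sum_{j=0}^m\epsilon_j\leq\frac14 .
\label{eq:alg}
\end{equation}
Here $\epsilon_j$ is the supremum of $|r_j(\omega)|$ over real unit
vectors $\omega$ and over $B$. The coefficients depend smoothly on $B$.
\end{lemma}

\proof Let $\Delta(\eta)$ be the value of $\det B(k)$ at $\kappa=1$,
$\mu=\eta_A\eta_A$. It is a polynomial of degree at most $2\ell$. By
compactness there is an $R>1$ such that $|\Delta(\zeta\omega)|$ has a
uniform positive lower bound for $|\zeta|\leq R$. Expand
$1/\Delta=\sum_jf_j$ at $\eta=0$ in homogeneous polynomials. Cauchy's
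inequality in $\zeta$ gives $|f_j(\omega)|\leq CR^{-j}$.

Put $f=\sum_{j<n}f_j$, and let $r_j$ be the homogeneous parts of
$1-f\Delta$. They vanish unless $n\leq j<n+2\ell$, and they involve only
the $f_i$ with $n-2\ell\leq i<n$. Hence $\sum_j\epsilon_j\leq C'R^{-n}$,
with $C'$ independent of $n$. Fix $n$ so that this is at most $1/4$, and
let $m\geq n+2\ell$. Then
\begin{displaymath}
\kappa^m-\kappa^{m-\ell}f(\eta/\kappa)\det B(k)
-\sum_jr_j(\eta)\kappa^{m-j}
\end{displaymath}
is a polynomial which vanishes where $p=0$ and $\kappa\neq0$. The
quadratic form $p$ has rank at least three and is therefore irreducible.
So this polynomial equals $Q'p$ for some $Q'$. Finally, set
$Q=\kappa^{m-\ell}f(\eta/\kappa)\,{\rm adj}\,B(k)$. \qed

\subsection{The linear problem}

Consider
\begin{equation}
g^{ab}\nabla_a\nabla_b\Phi=F,\qquad
\left.B^a\nabla_a\Phi\right|_\cT=G,
\label{eq:lin}
\end{equation}
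with given smooth coefficients $a=(g,B)$. Coefficients defined on $\cT$
are extended into a collar and cut off.

\begin{lemma}
\label{lem:est}
Let $a$ take values in a compact set on which the slices are space-like
and, over $\cT$, the boundary is time-like and $B$ is admissible. There is
an $m_0$, depending only on this set, such that smooth solutions of
(\ref{eq:lin}) satisfy
\begin{equation}
\|\Phi\|_m^2(t)+[\Phi]_m^2(t)\leq C\left\{\|\Phi\|_m^2(0)+|G|_{m-1}^2(t)
+\int_0^t\left(\|F\|_{m-1}^2+\|a\|_m^2\|\Phi\|_{m-1}^2\right)\right\}
\label{eq:tame}
\end{equation}
for $m\geq m_0$. The constant depends on the compact set, on $m$ and
$t_1$, and on $\sup_t\|a\|_{m-1}$. If it is allowed to depend on
$\sup_t\|a\|_m$, then (\ref{eq:strong}) holds.
\end{lemma}

\proof Choose $m_0\geq d+4$ so large that Lemma \ref{lem:alg} applies in
each boundary chart of a fixed finite atlas. Let $\cR$ be the expression
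in braces in (\ref{eq:tame}) plus $\int_0^t\|\Phi\|_m^2$. By Gronwall's
lemma, both assertions follow once the left side of (\ref{eq:tame}) is
bounded by $C\cR$. We call a function on $\cT_t$ {\em controlled} if the
square of its $L^2$ norm is at most $C\cR$.

{\em Step 1: lower order terms.} Let $c$ be a smooth function of $a$ and
the coordinates. If $|\alpha|,|\beta|\leq m$ and
$|\alpha|+|\beta|\leq m+1$, then
\begin{equation}
\|\partial^\alpha c\;\partial^\beta\Phi\|_0\leq
C\left(\|\Phi\|_m+\|a\|_m\|\Phi\|_{m-1}\right).
\label{eq:prod}
\end{equation}
Indeed, after the chain rule is applied, every factor except one of
highest order carries at most $(m+1)/2<m-1-d/2$ derivatives. By Sobolev's
inequality such a factor is bounded pointwise by the norm
$\|\cdot\|_{m-1}$. The trace inequality now shows that
$\partial^\alpha c\,\partial^\beta\Phi$ is controlled if
$|\alpha|,|\beta|\leq m-1$ and $|\alpha|+|\beta|\leq m$.

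These bounds cover the terms produced by the connection and by a partition
of unity on $\Sigma$. Interior patches are handled by the standard energy
estimate. We may thus assume that $\nabla=\partial$ and that $\Phi$ is
supported in a boundary chart of small spatial diameter.

For a homogeneous polynomial $P(k)$ whose coefficients are smooth
functions of $a$ and the coordinates, let $P(\partial)$ be the
corresponding operator with the coefficients written on the left. If
$\deg P=m-1$ and $w=P(\partial)\Phi$, then (\ref{eq:lin}) and
(\ref{eq:prod}) give $\rho(w)\leq C\cR$. So Lemma \ref{lem:flux} applies
to the components of $w$ with errors $C\cR$. If $\deg P+\deg P'=m$, then
$P(\partial)P'(\partial)\Phi-(PP')(\partial)\Phi$ is controlled.

{\em Step 2: multiples of $p$ and of $B$.} If $\deg Q'=m-2$, then
$(Q'p)(\partial)\Phi$ equals $Q'(\partial)F$ up to controlled terms. It is
therefore controlled, by the trace inequality.

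Next let $\deg Q=m-1$. We claim that $(QB)(\partial)\Phi$ is controlled.
Since $g^{xx}>0$, we may divide by $p$ and assume that $Q$ has degree at
most one in $k_x$. It then suffices to control the first derivatives of
$w=B^a\partial_a\partial^\beta\Phi$, where $\partial^\beta$ is tangential
to $\cT$ and $|\beta|=m-2$. Up to controlled terms, the tangential
derivatives of $w$ are derivatives of $G$ of order $m-1$. The transversal
derivative $Lw$ is then controlled by (\ref{eq:fL}).

{\em Step 3: tangential derivatives.} For $0\leq j\leq m$ set
\begin{displaymath}
Y_j^2=\sum_{A_1,\dots,A_j}\int_{\cT_t}
\left|(\eta_{A_1}\cdots\eta_{A_j}\kappa^{m-j})(\partial)\Phi\right|^2 .
\end{displaymath}
Apply (\ref{eq:fK}) to
$w=(\eta_{A_1}\cdots\eta_{A_j}\kappa^{m-j-1})(\partial)\Phi$ and sum over
the indices. This gives $Y_{j+1}\leq Y_j+C\sqrt\cR$, and hence
\begin{equation}
Y_j\leq Y_0+C\sqrt\cR .
\label{eq:chain}
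\end{equation}

{\em Step 4: the remainder.} Fix a time and regard
$v=\kappa^{m-j}(\partial)\Phi$ as a compactly supported function of $y$.
Freeze the frame $e_A$, the coefficients of $r_j$ and the density of the
measure at the centre of the patch. Since
$|r_j(\eta)|\leq\epsilon_j|\eta|^j$ for real $\eta$, Plancherel's theorem
gives
\begin{displaymath}
\int|r_j(\partial)v|^2\leq\epsilon_j^2\sum_{A_1,\dots,A_j}
\int|(\eta_{A_1}\cdots\eta_{A_j})(\partial)v|^2 .
\end{displaymath}
The sum on the right is equivalent to the squared $L^2$ norm of all
$y$-derivatives of $v$ of order $j$. Unfreezing therefore replaces
$\epsilon_j$ by $\epsilon_j+\delta$, where $\delta$ is at most a constant
times the diameter of the patch. This constant depends only on $m$, the
compact set and the $C^1$ norm of $a$. We choose the partition of unity so
fine that $(m+1)\delta\leq1/4$. Integration in time yields
\begin{displaymath}
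\|(r_j\kappa^{m-j})(\partial)\Phi\|_{L^2(\cT_t)}
\leq(\epsilon_j+\delta)Y_j+C\sqrt\cR .
\end{displaymath}

{\em Step 5: conclusion.} Apply the identity (\ref{eq:alg}) to $\Phi$.
Steps 2--4 give $Y_0\leq\frac12Y_0+C\sqrt\cR$. By (\ref{eq:chain}),
$P(\partial)\Phi$ is then controlled for every monomial $P$ of degree $m$
in $\kappa$ and $\eta$. Monomials containing $\mu$ follow from
(\ref{eq:fL}) by induction on the power of $\mu$. Thus
$[\Phi]_m^2\leq C\cR$. Applying (\ref{eq:fT}) to $\partial^\beta\Phi$ with
$|\beta|\leq m-1$ gives $\|\Phi\|_m^2\leq C\cR$. \qed

For existence we start from the uncoupled Sommerfeld problem, which is a
linear special case of Theorem 1 of \cite{KRSW}. It states that for
$B^a=K^aI$ and $F,G=O(t^\infty)$, problem (\ref{eq:lin}) has a unique
smooth solution $\Phi=O(t^\infty)$.

\begin{lemma}
\label{lem:exist}
The same statement holds for every smooth admissible $B$.
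\end{lemma}

\proof Uniqueness follows from Lemma \ref{lem:est}. After subtracting a
solution of the Sommerfeld problem we may assume $F=0$. Write
$B(k)=B_K\kappa+B_A\eta_A+B_L\mu$ and put
\begin{displaymath}
B_\nu(k)=B_K\kappa+\nu B_A\eta_A+\nu^2B_L\mu,\qquad 0\leq\nu\leq1 .
\end{displaymath}
This deformation replaces $\zeta$ by $\nu\zeta$ in (\ref{eq:disc}). Hence
every $B_\nu$ is admissible, and $B_K$ is invertible.

For $H=O(t^\infty)$ on $\cT$, let $\Phi_H$ be the solution with Sommerfeld
datum $H$, and set $A_\nu H=B_\nu^a\nabla_a\Phi_H|_\cT$. For large $m$,
Lemma \ref{lem:est} applied to $B_0$ and to $B_\nu$ gives
\begin{displaymath}
[\Phi_H]_m\leq C|H|_{m-1},\qquad
|H|_{m-1}\leq C[\Phi_H]_m\leq C'|A_\nu H|_{m-1},
\end{displaymath}
uniformly in $\nu$. Pass to the closures of the $O(t^\infty)$ sections in
$H^{m-1}(\cT)$. There the $A_\nu$ form a norm continuous family of bounded
operators with a uniform lower bound. Since $A_0=B_K$ is invertible, the
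method of continuity shows that $A_1$ is invertible. By injectivity,
$H=A_1^{-1}G$ does not depend on $m$. So $H$ is smooth and $O(t^\infty)$,
and $\Phi_H$ is the required solution. \qed

\subsection{The quasilinear problem}
\label{sec:iter}

The difference of two solutions satisfies (\ref{eq:lin}) with coefficients
$g(\Phi)$, $B(\Phi)$ and with $\|F\|_{m-1}\leq C\|\Phi-\Phi'\|_m$. Its
boundary datum is
\begin{displaymath}
G-G'+b(\Phi)-b(\Phi')-\left(B^a(\Phi)-B^a(\Phi')\right)\nabla_a\Phi'.
\end{displaymath}
By the trace inequality, the terms after $G-G'$ have
$|\cdot|_{m-1}^2\leq C\int_0^t\|\Phi-\Phi'\|_m^2$. Lemma \ref{lem:est} and
Gronwall's lemma give (\ref{eq:lip}), and with it uniqueness.

For existence write $\Phi=\bar\Phi+u$, with $\bar\Phi$ as in the
definition of compatibility. Starting from $u_0=0$, we solve
\begin{eqnarray*}
g^{ab}(\bar\Phi+u_n)\nabla_a\nabla_bu_{n+1}&=&\bar F+{\cal F}(u_n,\nabla u_n),\\
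B^a(\bar\Phi+u_n)\nabla_au_{n+1}&=&\bar G+{\cal G}(u_n).
\end{eqnarray*}
Here $\bar F,\bar G=O(t^\infty)$ are the residuals of $\bar\Phi$. The
smooth functions ${\cal F}$ and ${\cal G}$ collect the remaining terms of
(\ref{eq:wave},\ref{eq:bc}) and vanish when their arguments do. Lemma
\ref{lem:exist} provides $u_{n+1}=O(t^\infty)$.

Fix a compact neighbourhood in ${\cal O}$ of the values of $\bar\Phi$ on
an initial time interval, and fix $m\geq m_0$. Choose $\delta>0$ so that
$\|u\|_m\leq\delta$ keeps $\bar\Phi+u$ in this neighbourhood. If
$\|u_n\|_m\leq\delta$ on $[0,t_*]$, then (\ref{eq:strong}) and the trace
inequality give
\begin{displaymath}
\|u_{n+1}\|_m^2(t)\leq C\varepsilon+C\int_0^t\|u_n\|_m^2,\qquad
\varepsilon=|\bar G|_{m-1}^2(t_*)+\int_0^{t_*}\|\bar F\|_{m-1}^2 .
\end{displaymath}
The constant depends on $\bar\Phi$ only through its $C^{m+2}$ norm. By
induction,
\begin{equation}
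\|u_n\|_m^2(t)\leq C\varepsilon e^{Ct}\quad\mbox{for all } n,
\qquad\mbox{provided that } C\varepsilon e^{Ct_*}\leq\delta^2 .
\label{eq:small}
\end{equation}
The proviso holds for small $t_*$.

Let $m'>m$, and suppose the iterates are bounded in $\|\cdot\|_{m'-1}$.
Then (\ref{eq:tame}) and the argument for (\ref{eq:prod}) give
$\|u_{n+1}\|_{m'}^2\leq C'+C'\int_0^t\|u_n\|_{m'}^2$, so that
$\|u_n\|_{m'}^2\leq C'e^{C't}$. The iterates are therefore bounded in
every norm on the same interval. The difference estimate now gives
$\|u_{n+1}-u_n\|_{m'}^2\leq C''\int_0^t\|u_n-u_{n-1}\|_{m'}^2$. Hence they
converge in $C^\infty$ to a solution $u=O(t^\infty)$.

Finally, let $\Phi^\circ$ be a solution on $M$. Each Taylor coefficient of
$\bar\Phi$ at $t=0$ depends continuously on the initial data. For data
close to those of $\Phi^\circ$, Borel's construction thus gives a
$\bar\Phi$ close to $\Phi^\circ$ in $C^{m+2}(M)$. Then $\varepsilon$ is
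small with $t_*=t_1$, and (\ref{eq:small}) applies on all of $M$. This
proves (a) and (b).

\subsection{Necessity}
\label{sec:nec}

Let $T=\partial_t$ and $N=\partial_x$. Take a covector (\ref{eq:disc})
with $\zeta=re^{i\phi}$, $0<r<1$, $0<\phi<\pi$. Such covectors are dense
in ${\cal D}$, because $(\zeta,\omega)$ and $(-\zeta,-\omega)$ give the
same one. Multiplying by $i/\zeta$, we obtain a null covector $k$ with
\begin{displaymath}
k_A=i\omega_A,\qquad
2\,{\rm Re}\,k_t=(r^{-1}-r)\sin\phi>0,\qquad
2\,{\rm Re}\,k_x=(r^{-1}+r)\sin\phi>0 .
\end{displaymath}
These are the modes of the Kreiss theory, which grow in time and decay
away from the boundary.

Insert $\Phi=\varphi(x,y)\exp(nk_ax^a)\,v$ into (\ref{eq:strong}), where
$v\in\mathbb{C}^\ell$ and $\varphi$ is a fixed cutoff equal to one near
the origin. Divide by $n^{2m}\int_0^{t_1}e^{2nt\,{\rm Re}\,k_t}dt$ and let
$n\to\infty$. The initial term tends to zero exponentially. The interior
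source is $O(n)$ times the exponential, and the integration in $x$ gains a
factor $1/n$, so its contribution also tends to zero. What remains implies
$|k||v|\leq C|B(k)v|$, with $C$ independent of $k$. By homogeneity and
continuity this holds on all of ${\cal D}$. The proof of Theorem
\ref{thm:main} is complete.

\section{Geometric boundary conditions for the gravitational field}
\label{sec:einstein}

Given a background metric $\bar g$, let
$C_a=g_{ab}g^{cd}(\Gamma^b{}_{cd}-\bar\Gamma^b{}_{cd})$. With $\nabla^g$
the Levi-Civita connection of $g$, the reduced problem is
\begin{equation}
R_{ab}-\nabla^g_{(a}C_{b)}=\Lambda g_{ab},\qquad
\left.C_a\right|_\cT=0,\qquad \cB_{ab}=q_{ab}.
\label{eq:red}
\end{equation}
The first equation has principal part
$-\frac12g^{cd}\partial_c\partial_dg_{ab}$ and is of the form
(\ref{eq:wave}). There are as many boundary conditions as metric
components. They are affine in the first derivatives of $g$, so they have
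the form (\ref{eq:bc}).

\subsection{The boundary symbol}

\begin{lemma}
\label{lem:symbol}
The boundary conditions in (\ref{eq:red}) are admissible for every metric
with space-like slices and time-like boundary.
\end{lemma}

\proof Let $k\in{\cal D}$ and rotate the frame so that $\omega=e_1$. The
indices $i,j$ run from $2$ to $d-1$, and $\alpha,\beta$ run over $0,1,N$.
With $z=\zeta^2$,
\begin{displaymath}
s:=k_0=\frac{1+z}{2},\qquad k_1=\zeta,\qquad k_i=0,\qquad
\lambda:=k_N=\frac{1-z}{2}.
\end{displaymath}
The symbol acts on a symmetric tensor $h_{ab}$ through the substitutions
\begin{equation}
\gamma_{ab|c}\to k_ch_{ab},\qquad
\chi_{ab}\to\frac12\left(\lambda h_{ab}-k_ah_{Nb}-k_bh_{Na}\right),\qquad
C_a\to k^bh_{ab}-\frac12k_ah^b{}_b .
\label{eq:subst}
\end{equation}
We keep the same letters for the resulting expressions. Assume $C_a=0$ and
$\cB_{ab}=0$. We must show that $h=0$.

{\em Mixed components.} Fix $i$, and put $v_\alpha=h_{\alpha i}$ and
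$V=v_0-v_N$. Then
\begin{equation}
2\cB_{1i}=(s+\lambda)v_1+\zeta V,\qquad
2\cB_{0i}=(s+\lambda)v_0+sV+\frac{\zeta v_1}{2\sigma},\qquad
C_i=-sv_0+\zeta v_1+\lambda v_N .
\label{eq:odd}
\end{equation}
Since $s+\lambda=1$, the first two equations give $v_1=-\zeta V$ and
$v_0=-(s-z/(2\sigma))V$. The third becomes
\begin{displaymath}
\left[1-\left(1-\sigma^{-1}\right)z^2\right]V=0 .
\end{displaymath}
As $0\leq1-\sigma^{-1}<1/2$ and $|z|\leq1$, we conclude that $v_\alpha=0$.

{\em Remaining components.} We have
$2\cB_{ij}=h_{ij}+Z\delta_{ij}/(d-2)$. Thus $h_{ij}$ is determined by its
trace $\psi=\delta^{ij}h_{ij}$, and
\begin{equation}
\psi+Z=0 .
\label{eq:e1}
\end{equation}
Put $h'_{\alpha\beta}=h_{\alpha\beta}+\psi g_{\alpha\beta}$. The equations
$C_\alpha=0$ read
$k^\beta h'_{\alpha\beta}-\frac12k_\alpha h'^\beta{}_\beta=0$. They are
three independent conditions on six unknowns, because trace reversal is
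invertible in three dimensions and $k\neq0$. Since $k$ is null, the
tensors $2k_{(\alpha}\xi_{\beta)}$ form a three-dimensional space of
solutions. Therefore
\begin{equation}
h_{\alpha\beta}=k_\alpha\xi_\beta+k_\beta\xi_\alpha-\psi g_{\alpha\beta}.
\label{eq:even}
\end{equation}
It follows that
\begin{eqnarray*}
&&h_{00}=2s\xi_0+\psi,\qquad h_{01}=s\xi_1+\zeta\xi_0,\qquad
h_{11}=2\zeta\xi_1-\psi,\qquad h_{AA}=2\zeta\xi_1,\\
&&\chi_{00}=\frac12\lambda\psi-s^2\xi_N,\qquad
\chi_{01}=-s\zeta\xi_N,\qquad \chi_{AA}=-z\xi_N .
\end{eqnarray*}
Using $s^2-z=\lambda^2$, we find
\begin{displaymath}
\theta=-z\xi_0,\qquad
Z=2\lambda^2\xi_0+s\psi-\frac72\sigma s\zeta\xi_1 .
\end{displaymath}
With $U=\xi_0-\xi_N$, the other three boundary conditions are
\begin{eqnarray}
\sigma\cB_{AA}&=&\sigma(zU+2s\zeta\xi_1)+Z=0,\label{eq:e2}\\
\cB_{01}&=&s\zeta U+\left(s^2-\frac z8\right)\xi_1
   -\frac{\zeta\psi}{4\sigma}=0,\label{eq:e3}\\
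2\cB_{00}&=&2s^2U+\psi+Z-\frac{z\xi_0}{4\sigma}=0.\label{eq:e4}
\end{eqnarray}
Equations (\ref{eq:e1}) and (\ref{eq:e2}) give
$\psi=\sigma(zU+2s\zeta\xi_1)$. With this, (\ref{eq:e3}) factorizes as
\begin{equation}
\frac18(2+z)(\xi_1+2\zeta U)=0 .
\label{eq:factor}
\end{equation}
Hence $\xi_1=-2\zeta U$ and $\psi=-\sigma z(1+2z)U$. Equations
(\ref{eq:e4}) and (\ref{eq:e1}) now reduce to
\begin{displaymath}
\begin{pmatrix}(1+z)^2&-z\\ z(2-z^2)&(1-z)^2\end{pmatrix}
\begin{pmatrix}2\sigma U\\ \xi_0\end{pmatrix}=0 .
\end{displaymath}
The determinant is $(1-z^2)^2+z^2(2-z^2)=1$. So $U=\xi_0=0$, and then
$\xi_1=\xi_N=\psi=0$. \qed

Together with Theorem \ref{thm:main}, this proves part (c) of Theorem
\ref{thm:einstein}. For $d=3$ the only nonconstant pivot in the
elimination is the factor $2+z$ in (\ref{eq:factor}). The determinant of
the symbol thus has simple zeros at $\zeta^2=-2$, and it is not a power of
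a linear form. By Lemma \ref{lem:old}, the theorem of \cite{KRSW} does not
cover (\ref{eq:red}).

\begin{remark}
\label{rem:sharp}
{\rm Suppose (\ref{eq:geo}) is replaced by conditions built from
$\gamma_{ab}$ and $\chi_{ab}$ with no auxiliary structure. At a plane
boundary in Minkowski spacetime, the determinant of the symbol is then
invariant under the boosts of the boundary. At $\zeta=1$ the covector $k$
is real, null and tangent to the boundary, so a boost rescales it. The
determinant is homogeneous of positive degree and must therefore vanish
there. Such conditions are not admissible.

For $d=2$, auxiliary structure does not help. Every solution of $C_a=0$ in
(\ref{eq:subst}) is then of the form $2k_{(a}\xi_{b)}$. Its induced metric
and its extrinsic curvature $-k_ak_b\xi_N$ involve only $(s,\zeta)$. Three
geometric conditions give a determinant which is a homogeneous polynomial
of positive degree in $(s,\zeta)$. It has a zero on ${\cal D}$, because
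$\zeta\mapsto\zeta/s=2\zeta/(1+\zeta^2)$ maps the closed unit disc onto
the Riemann sphere.}
\end{remark}

\subsection{Existence}
\label{sec:existence}

Take the metric $\bar g$ of (\ref{eq:compat}) as the background. Then
$C_a(\bar g)=0$, so $\bar g$ solves (\ref{eq:red}) up to $O(t^\infty)$.
Section \ref{sec:iter} provides a solution $g=\bar g+O(t^\infty)$ of
(\ref{eq:red}), which induces the given data. The Bianchi identity implies
\begin{displaymath}
g^{bc}\nabla^g_b\nabla^g_cC_a+R_a{}^bC_b=0 .
\end{displaymath}
Moreover $C_a=O(t^\infty)$ and $C_a|_\cT=0$. The energy flux
$\Theta(T,N)=(Tw)(Nw)$ vanishes for each component $w$ of $C_a$. The
energy estimate therefore gives $C_a=0$. Hence $R_{ab}=\Lambda g_{ab}$,
which proves (a).

\subsection{Geometric uniqueness and stability}

We first show that the data determine the position of the boundary to
infinite order at the corner.

\begin{lemma}
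\label{lem:corner}
Let $g$ and $g'$ be smooth solutions with the same data. There is a
diffeomorphism $\Psi$ between neighbourhoods of $\Sigma_0$ in $M$ which
fixes $\Sigma_0\cup\cT$ pointwise and satisfies $\Psi^*g'=g+O(t^\infty)$.
\end{lemma}

\proof Extend both metrics smoothly to an open manifold containing $M$.
Let $\Psi$ identify points having the same Gaussian normal coordinates,
based on $\Sigma_0$, for $g$ and for $g'$. In such coordinates the
Einstein equations determine the Taylor series of the metric from the two
fundamental forms. This holds at interior points of $\Sigma_0$ and, by
continuity, at the corner. So $\Psi^*g'=g+O(t^\infty)$ on $M$. The map
$\Psi$ is the identity on $\Sigma_0$. Since $g=g'$ at the corner, $d\Psi$
is the identity there.

For a time-like embedding $j$ of $\cT$, let $\cB[j]$ denote
(\ref{eq:B00})--(\ref{eq:BAB}) evaluated on the metric and extrinsic
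curvature that $j$ induces from $g'$. This is a quasilinear second order
operator in $j$. Let $\iota$ be the inclusion and $\iota'=\Psi\circ\iota$.
Then $\cB[\iota]=q$ and $\cB[\iota']=q+O(t^\infty)$. In local coordinates
we also have $\iota'-\iota=O(t^2)$.

Suppose that $\iota'-\iota=t^n\xi(y)+O(t^{n+1})$ with $n\geq2$. At order
$t^{n-2}$, only $\partial_t^2j$ contributes to $\cB[\iota']-\cB[\iota]$.
Recall that $dt(e_A)=0$. Up to the common factor
$n(n-1)\,dt(T)^2\,t^{n-2}$, the only variations at this order are
\begin{displaymath}
\delta\chi_{00}=-\xi_N,\qquad \delta\gamma_{00|0}=2\xi_0,\qquad
\delta\gamma_{0A|0}=\xi_A .
\end{displaymath}
They give
\begin{equation}
\delta\cB_{AA}=\frac{2\xi_0}{\sigma},\qquad
\delta\cB_{0A}=\xi_A,\qquad
\delta\cB_{00}=2\xi_0-\xi_N .
\label{eq:recursion}
\end{equation}
Therefore $\xi=0$, and by induction $\iota'-\iota=O(t^\infty)$.

Write $\Psi(p)=\exp_pX(p)$ using an auxiliary Riemannian metric. We have
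shown that $X|_\cT=O(t^\infty)$. Subtract from $X$ an $O(t^\infty)$
extension of $X|_\cT$ to $M$. The modified map has the same Taylor series
at $\Sigma_0$ and fixes $\cT$ pointwise. \qed

To prove (b), we may now assume that $g'=g+O(t^\infty)$. As in
\cite{AA1,AA2}, we pass to the harmonic gauge by a wave map with Dirichlet
data. We use the following classical fact. If $\bar F=O(t^\infty)$ and
${\cal F}(0,0)=0$, the semilinear problem
\begin{equation}
g'^{ab}\nabla_a\nabla_bX=\bar F+{\cal F}(X,\nabla X),\qquad X|_\cT=0,
\label{eq:dir}
\end{equation}
has a smooth solution $X=O(t^\infty)$ for a short time. (For linear
solvability see \cite{Hor,BS}. Steps 1 and 2 of Lemma \ref{lem:est}, with
the identity in place of $B(k)$, control all derivatives of order $m$ on
$\cT$. So (\ref{eq:tame}) holds and the iteration of Sect.~\ref{sec:iter}
applies.)

Consider maps $\varphi(p)=\exp_pX(p)$ from $(M,g')$ to an extension of
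$(M,g)$. The wave map equation has the form (\ref{eq:dir}), because the
identity satisfies it up to $O(t^\infty)$. The solution $\varphi$ fixes
$\Sigma_0\cup\cT$ pointwise and is $C^1$ close to the identity for small
$t$. It is therefore a diffeomorphism between neighbourhoods of $\Sigma_0$
in $M$.

Put $g''=\varphi_*g'$. The wave map equation says that $C_a(g'')=0$
relative to the background $g$. Since $\varphi$ fixes $\cT$, we have
$\cB(g'')=\cB(g')=q$. Also $g''=g+O(t^\infty)$. Thus $g''$ and $g$ solve
(\ref{eq:red}) with the same background and the same data. Theorem
\ref{thm:main} gives $g''=g$, which proves (b).

For (d), note that by (\ref{eq:recursion}) the components $\cB_{00}$,
$\cB_{0A}$ and $\cB_{AA}$ of the equation $\cB[j]=q$ can be solved for
$\partial_t^2j$. The values of $j$ and $\partial_tj$ at $t=0$ are fixed by
the corner data. Hence each Taylor coefficient of the embedding of $\cT$
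into Gaussian coordinates depends continuously on the data set. The same
is true of each Taylor coefficient of the metric in these coordinates.

Now take compatible data close to those of $g$. Extend the change in the
embedding off $\cT$ with a fixed cutoff, add it to the Gaussian coordinate
map of $g$, and pull back the new Gaussian metric. This produces a formal
solution whose Taylor coefficients, up to any prescribed order, are close
to those of $g$. Borel's construction then gives a metric $\bar g$ which
satisfies (\ref{eq:compat}) for the new data and is as close to $g$ in
$C^{m+2}(M)$ as we wish. Use it as background and as $\bar\Phi$. Its
residuals are small on all of $M$, so (\ref{eq:small}) and
Sect.~\ref{sec:existence} prove (d). The proof of Theorem
\ref{thm:einstein} is complete.

\subsection{Reflection from a plane boundary}

Let $d=3$, and linearize about the half-space $x\leq0$ of Minkowski
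spacetime with the flat connection on $\cT$ and $q_{ab}=0$. We drop the
normalization $s+\lambda=1$, so that $\zeta^2=s^2-\lambda^2$. A reflected
plane wave has $\lambda=s\cos\vartheta$, where $0\leq\vartheta<\pi/2$ is
the angle of incidence. The incident wave has the same $(s,\zeta)$ and the
opposite $\lambda$.

The two polarizations decouple. In each of them, the boundary values of
$\gamma_{ab}$ and $\chi_{ab}$ for a gauge wave do not depend on $\lambda$.
Let $\Delta(s,\lambda)$ be the determinant of $\cB$ on the gauge waves
together with a gravitational wave of unit amplitude. By Cramer's rule,
the ratio of reflected to incident gravitational amplitude is
$R=-\Delta(s,-\lambda)/\Delta(s,\lambda)$.

For the polarization (\ref{eq:even}) the amplitude is $\psi$. The
determinant is homogeneous of degree seven, and for $s+\lambda=1$ it is a
constant multiple of $2+z$. Hence
$\Delta_+\propto(s+\lambda)^6(3s+\lambda)$. For the other polarization,
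the gauge wave is $(v_0,v_1,v_N)=(s,\zeta,\lambda)$ and the unit wave is
$(0,\lambda,-\zeta)/s$. The first two expressions in (\ref{eq:odd}) give
$\Delta_\times\propto(s+\lambda)^3$. Therefore
\begin{equation}
|R_+|=\frac{3-\cos\vartheta}{3+\cos\vartheta}\,
\tan^{12}\frac\vartheta2,\qquad
|R_\times|=\tan^6\frac\vartheta2 .
\label{eq:refl}
\end{equation}
For comparison, the scalar Sommerfeld condition gives
$\tan^2(\vartheta/2)$. The Weyl component $\Psi_0$ of these waves is
proportional to $(s+\lambda)^2$. So the second order condition $\Psi_0=0$
(see \cite{RRS}) gives $\tan^4(\vartheta/2)$. The reflected field also
contains gauge waves, which carry no curvature and are not measured by
(\ref{eq:refl}).

\section{Conclusion}

The energy method for coupled wave equations extends from triangular
Sommerfeld conditions to every first order boundary condition that permits
the estimate (\ref{eq:strong}). For Einstein's equations the larger class
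contains the condition (\ref{eq:geo}). It gives a strongly well posed and
geometrically unique IBVP in terms of the intrinsic metric and extrinsic
curvature of an arbitrary time-like boundary. This answers the question
raised at the end of \cite{KRSW}, with ``geometric'' understood as in
\cite{AA1,AA2}.

The results are local in time, and we have not tried to minimize the order
$m_0$. The tensor $q_{ab}$ refers to a foliation and a connection on the
boundary. We give no rule for comparing data that belong to different
choices without solving the equations, so the strongest form of
Friedrich's question \cite{F09} is not settled here. Finally,
(\ref{eq:refl}) concerns a plane boundary. Terms algebraic in
$\gamma_{ab}$ can be added to $\cB_{ab}$ without affecting the proofs. How
to choose them for good absorption and long-time stability at a spherical
boundary remains to be studied.

\end{document}
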